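# Symmetry and Classification of Extremals for Hardy–Sobolev–Maz'ya Inequalities of Grushin Type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical equation for the Baouendi–Grushin operator has exactly one positive solution, up to dilations and translations, in all dimensions and for every order of degeneracy. No symmetry or decay is assumed. This completes the classification begun by Monti and Morbidelli. The main step is a cylindrical symmetry theorem for Hardy–Sobolev–Maz'ya equations driven by any power $0<s\le1$ of this operator. It is proved by moving planes, with pointwise comparison replaced by comparison of mass concentration. We also prove nondegeneracy for $s=1$, and obtain an explicit range of negative Hardy coefficients in which the extremals of the classical Hardy–Sobolev–Maz'ya inequality are symmetric and unique.

## 1. Introduction

This article is concerned with the problem

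$$
L^su-\beta\frac{u}{|x|^{2s}}=\frac{u^{p}}{|x|^t}\ \text{ in }\mathbb R^N,\qquad u\ge0,\quad u\in\mathcal H\setminus\{0\}, \tag{1.1}
$$

where $(x,y)\in\mathbb R^N=\mathbb R^k\times\mathbb R^m$, $k,m\ge1$, and

$$L=-\Delta_x-(1+\gamma)^2|x|^{2\gamma}\Delta_y$$

is the Baouendi–Grushin operator. The exponent is critical:

$$p+1=2^*_t=\frac{2(Q-t)}{Q-2s},\qquad Q=k+(1+\gamma)m .$$

The energy space $\mathcal H$, with norm $\|u\|=\|L^{s/2}u\|_{L^2}$, is described in Section 2. Unless stated otherwise, $\gamma>0$, $0<s\le1$, and

$$
\text{either }\ \beta=t=0,\qquad\text{or }\ k>2s,\quad 0\le\beta<\mathcal C_{k,s},\quad 0\le t<2s. \tag{1.2}
$$

Here $\mathcal C_{k,s}=2^{2s}\Gamma^2(\frac{k+2s}4)/\Gamma^2(\frac{k-2s}4)$ is the Hardy constant of $\mathbb R^k$. Problem (1.1) is the Euler–Lagrange equation of the inequality

$$
S\Big(\int_{\mathbb R^N}\frac{|u|^{2^*_t}}{|x|^t}\Big)^{2/2^*_t}\le\|u\|^2-\beta\int_{\mathbb R^N}\frac{u^2}{|x|^{2s}}. \tag{1.3}
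$$

For $\gamma=0$ and $s=1$, (1.3) is Maz'ya's inequality [Maz]. Badiale and Tarantello [BT] found extremals for $\beta=0$. Cylindrical symmetry of positive solutions was proved by moving planes in [FMS] and [GM]. Symmetric solutions solve an equation on hyperbolic space [CFMS], and Mancini and Sandeep [MS] used this to prove uniqueness. For $\gamma=0$ and $0<s<1$, Mallick [Ma] proved the inequality, the existence of extremals and cylindrical symmetry. His paper is our starting point.

For $\gamma>0$ the obstacle has been symmetry in $x$, already for the model equation

$$
Lu=u^{\frac{Q+2}{Q-2}},\qquad u>0\ \text{ in }\mathbb R^N, \tag{1.4}
$$

which belongs to the Sobolev inequality of [FGW]. Monti and Morbidelli [MM] found a Kelvin transform for $L$ and reduced (1.4) to a problem in a ball of $\mathbb R^k$. They proved uniqueness for $k=m=1$, and uniqueness *among solutions radial in $x$* for $k\ge3$, $m=1$. Further uniqueness results in the class of solutions radial in $x$ follow from [MS] and [DSWZ], and for $\gamma=1$ from the work of Garofalo and Vassilev [GV]. For extremals, Beckner [Be] treated $\gamma=1$ in low dimensions, and Monti [Mo] obtained a rearrangement for $k=1$. As far as we know, radial symmetry in $x$ has remained open for general $k,m,\gamma$, even for extremals.

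We begin with existence.

**Theorem 1.1.** *Inequality (1.3) holds with a best constant $S>0$, which is attained. Every extremal is a constant multiple of a solution of (1.1).*

The next two theorems are the main results.

**Theorem 1.2.** *Every solution $u$ of (1.1) is cylindrically symmetric: there is $y_0\in\mathbb R^m$ such that $u$ depends only on $|x|$ and $|y-y_0|$. Moreover, $u$ is nonincreasing in $|y-y_0|$, and $\int_{|y-y_0|<\ell}u(x,y)\,dy$ is nonincreasing in $|x|$ for every $\ell>0$.*

**Theorem 1.3.** *Let $s=1$. There is a function $U=U(|x|,|y|)$, decreasing in both variables, such that the solutions of (1.1) are exactly*

$$
U_{\kappa,y_0}(x,y)=\kappa^{\frac{Q-2}2}U\big(\kappa x,\kappa^{1+\gamma}(y-y_0)\big),\qquad\kappa>0,\ y_0\in\mathbb R^m .
$$

*The solution $U$ is nondegenerate: the solutions $\phi\in\mathcal H$ of*

$$
L\phi-\beta|x|^{-2}\phi=p|x|^{-t}U^{p-1}\phi \tag{1.5}
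$$

*form the $(m+1)$-dimensional space spanned by the derivatives of $U_{\kappa,y_0}$ with respect to $(\kappa,y_0)$ at $(1,0)$.*

**Corollary 1.4.** *For all $k,m\ge1$ and $\gamma>0$, every solution $u\in C^2(\mathbb R^N)$ of (1.4) is one of the functions $U_{\kappa,y_0}$ with $\beta=t=0$. For $\gamma=1$,*

$$U(x,y)=\Big(\frac{k(Q-2)}{(1+|x|^2)^2+|y|^2}\Big)^{\frac{Q-2}4}.$$

These results also give new information for $\gamma=0$. When $\beta<0$, the Hardy term has the wrong monotonicity for moving planes, and little is known about the symmetry of extremals; see [CMN, Appendix B]. We compare this problem with a Grushin problem in a higher dimension.

**Theorem 1.5.** *Let $\gamma=0$, $s=1$, $k\ge3$, $0<t<2$ and $\beta<0$. Suppose that some integer $n>k$ satisfies*

$$
-\beta\le\frac{(n-k)(k-2)}4,\qquad n-2+m\sqrt{\frac{n-2}{k-2}}\le\frac4{p-1}.
$$

*Then (1.3) has extremals. They are cylindrically symmetric, and unique up to multiples, dilations and translations in $y$.*

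As $t\to2$, this covers $-\beta\le(1-o(1))\frac{k-2}{p-1}$. Symmetry fails for $-\beta\ge\frac{k-1}{p-1}-\frac{(k-2)^2}4$ by [GM]. So the range has the correct order, although we do not claim that it is optimal. We do not treat the endpoint $\beta=\mathcal C_{k,s}$, or uniqueness for $s<1$.

Let us explain the proof of Theorem 1.2. Reflection in a plane $\{x_1=\lambda\}$ produces, for $s=1$, an error proportional to $(|x|^{2\gamma}-|x_\lambda|^{2\gamma})\Delta_yu_\lambda$. This has no sign, so the usual method of moving planes does not apply. However, once $u$ is known to be radially decreasing in $y$, the integral of $\Delta_yu_\lambda$ over a ball $\{|y|<\ell\}$ does have a sign. We therefore compare the integrals of $u$ and $u_\lambda$ over all such balls. Convexity makes the nonlinearity compatible with this order.

Several ingredients are borrowed. Comparison of partial mass concentrations comes from the theory of Steiner symmetrization [ATDL], and the integral form of moving planes from [CLO]. The use of convexity together with eigenvalues on half domains follows Pacella [Pa]. The mirror coupling of Brownian motions [LR] lets us treat all $s$ at once.

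The article is arranged as follows. Section 2 contains notation and known results. Inequality (1.3) is proved in Section 3, and Theorem 1.1 in Section 4. Section 5 contains the proof of Theorem 1.2. Theorem 1.3 and Corollary 1.4 are proved in Section 6, and Theorem 1.5 in Section 7. The Appendix proves an asymptotic lemma.

## 2. Notations and Preliminaries

**Notations.** We write $z=(x,y)$, $R=1+\gamma$, $2^*=2^*_0$ and $\nabla_\gamma=(\nabla_x,R|x|^\gamma\nabla_y)$. The heat kernel of $\mathbb R^m$ is $g_a(y)=(4\pi a)^{-m/2}e^{-|y|^2/4a}$, and $*$ is convolution in $y$. The dilations are the maps $u\mapsto\kappa^{(Q-2s)/2}u(\kappa x,\kappa^Ry)$. They preserve each term of (1.3), as do translations in $y$.

### 2.1. Definitions and the Notion of Solution

We regard $L$ as the Friedrichs operator of the form $\int|\nabla_\gamma u|^2$ on $C_c^\infty(\mathbb R^N)$, and put $P_\tau=e^{-\tau L}$. Let $B$ be Brownian motion in $\mathbb R^k$ with generator $\Delta_x$. The Fourier transform in $y$ and the Feynman–Kac formula give

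$$
P_\tau F(x,\cdot)=\mathbb E_x\big[g_{A_\tau}*F(B_\tau,\cdot)\big],\qquad A_\tau=R^2\int_0^\tau|B_{\tau'}|^{2\gamma}\,d\tau' . \tag{2.1}
$$

Thus $P_\tau$ has a positive symmetric probability kernel $p_\tau(z,z')$. Put

$$L^{-a}=\frac1{\Gamma(a)}\int_0^\infty\tau^{a-1}P_\tau\,d\tau,\qquad G=L^{-s}.$$

The space $\mathcal H$ is the completion of the domain of $L^{s/2}$ under $\|u\|=\|L^{s/2}u\|_2$. By Proposition 3.2 below, it is the function space $\{L^{-s/2}h:h\in L^2\}\subset L^{2^*}$. For $s=1$ it is the completion of $C_c^\infty(\mathbb R^N)$ under $\|\nabla_\gamma u\|_2$. Equations (1.1) and (1.5) are understood weakly, with test functions in $\mathcal H$.

### 2.2. Some Known Results

**(K1)** [St, Chapter III] The maximal function $h^*=\sup_\tau P_\tau|h|$ satisfies $\|h^*\|_2\le C\|h\|_2$.

**(K2)** [Her] If $k>2s$, then $(-\Delta_x)^s\ge\mathcal C_{k,s}|x|^{-2s}$. Since $L\ge-\Delta_x$ and the $s$-th power is operator monotone, $\|u\|^2\ge\mathcal C_{k,s}\int|x|^{-2s}u^2$.

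**(K3)** [FOT, Section 1.5] The space $\mathcal H$ is the extended space of a transient Dirichlet form. In particular, $\|\,|u|\,\|\le\|u\|$. If $\int|F\phi|\le C\|\phi\|$ for all $\phi\in\mathcal H$, then $GF\in\mathcal H$ and $\langle GF,\phi\rangle_{\mathcal H}=\int F\phi$.

**(K4)** [Pi] Let $T$ be a compact, positivity preserving operator on an $L^2$ space. If a linear operator $T'$ satisfies $|T'\phi|\le T|\phi|$ for all $\phi$, then $T'$ is compact.

**(K5)** [MM] Let $s=1$ and $d=(|x|^{2R}+|y|^2)^{1/2R}$. The Kelvin transform $u\mapsto d^{2-Q}u(x/d^2,y/d^{2R})$ is an isometry of $\mathcal H$. Every $C^2$ solution of (1.4) has a dilate which equals its own Kelvin transform.

## 3. The Fractional Hardy–Sobolev–Maz'ya Inequality for $L$

**Lemma 3.1.** *We have $p_1(z,z')\le\eta(x)$, where $\eta$ is bounded and tends to zero as $|x|\to\infty$. Hence, by scaling, $p_\tau\le C\tau^{-Q/2}$.*

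*Proof.* Since $g_{A_1}\le CA_{1/2}^{-m/2}$, the Markov property at time $1/2$ gives $|P_1F(z)|\le C\,\mathbb E_x[A_{1/2}^{-m/2}]\,\|F\|_1$. Let $J=\int_0^{1/2}|B_\tau|^{-1/2}d\tau$. By Jensen's inequality, $A_{1/2}^{-1}\le CJ^{4\gamma}$. The function $\mathbb E_xJ$ is bounded by a constant $c$ and tends to zero at infinity. The Markov property gives $\mathbb E_xJ^j\le j!\,c^{j-1}\mathbb E_xJ$ for every integer $j\ge1$. Take $j\ge2\gamma m$ and use Hölder's inequality. ∎

Define $\Theta(u)=\sup_{\tau>0}\tau^{(Q-2s)/4}\|P_\tau u\|_\infty$.

**Proposition 3.2.** *For $u\in\mathcal H$,*

$$
\Theta(u)\le C\|u\|,\qquad\|u\|_{2^*}\le C\,\Theta(u)^{2s/Q}\|u\|^{1-2s/Q}. \tag{3.1}
$$

*The embedding $\mathcal H\subset L^2_{loc}$ is compact, and (1.3) holds with $S>0$.*

*Proof.* We use Hedberg's argument [Hed]. Write $u=L^{-s/2}h$. Lemma 3.1 gives $\|P_\tau h\|_\infty\le C\tau^{-Q/4}\|h\|_2$, and integration in time gives the first inequality. Next,

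$$
u-P_\tau u=\frac1{\Gamma(s/2)}\int_0^\infty\big(a^{s/2-1}-(a-\tau)^{s/2-1}\mathbf 1_{a>\tau}\big)P_ah\,da .
$$

Hence $|u|\le\tau^{-(Q-2s)/4}\Theta(u)+C\tau^{s/2}h^*$. Optimizing in $\tau$ at each point and using (K1) gives the second inequality.

Suppose $u_n\rightharpoonup0$ in $\mathcal H$. For fixed $\tau$, $P_\tau u_n\to0$ pointwise and boundedly. The spectral theorem gives $\|u_n-P_\tau u_n\|_2\le\tau^{s/2}\|u_n\|$. So $u_n\to0$ in $L^2_{loc}$.

Finally, for $t>0$, Hölder's inequality gives

$$
\int\frac{|u|^{2^*_t}}{|x|^t}\le\Big(\int\frac{u^2}{|x|^{2s}}\Big)^{t/2s}\Big(\int|u|^{2^*}\Big)^{1-t/2s}. \tag{3.2}
$$

Together with (K2) and (3.1), this proves (1.3). ∎

## 4. Existence of Solution

### 4.1. Proof of Theorem 1.1

Let $(u_n)$ be a minimizing sequence with $\int|x|^{-t}|u_n|^{2^*_t}=1$. It is bounded in $\mathcal H$. By (3.1) and (3.2), $\Theta(u_n)$ is bounded away from zero. After dilations and translations in $y$, there are points $x_n$ with $|P_1u_n(x_n,0)|\ge c>0$. Since $|P_1u_n(z)|\le\eta(x)^{1/2^*}\|u_n\|_{2^*}$, the sequence $(x_n)$ is bounded.

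The probability densities $p_1((x_n,0),\cdot)$ are therefore uniformly bounded and, by (2.1), tight. As $(u_n)$ is bounded in $L^{2^*}$, no subsequence can tend to zero in $L^2_{loc}$. So a subsequence converges weakly and almost everywhere to some $u\ne0$.

Put $a=\int|x|^{-t}|u|^{2^*_t}\in(0,1]$. The Brezis–Lieb lemma [BL] gives $S\ge Sa^{2/2^*_t}+S(1-a)^{2/2^*_t}$. Hence $a=1$ and $u$ is an extremal.

If $u$ is any extremal, then so is $|u|$, by (K3). After multiplication by a constant, $u=G(Wu)$ and $|u|=G(W|u|)$, where $W=\beta|x|^{-2s}+|x|^{-t}|u|^{p-1}$. Thus $u^\pm=G(Wu^\pm)$. Since the kernel of $G$ is positive, one of $u^\pm$ vanishes. ∎

## 5. Cylindrical Symmetry of Positive Solutions

Fix a solution $u$ of (1.1), and put

$$f(x,a)=\beta|x|^{-2s}a+|x|^{-t}a^p,\qquad F=f(x,u).$$

By (K3), $u=GF$, so $u>0$ almost everywhere. Let

$$V=\partial_af(x,u)=V_0+V_1,\qquad V_0=\beta|x|^{-2s},\quad V_1=p|x|^{-t}u^{p-1}.$$

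We use two families of half spaces:

$$\text{(Y)}\quad\Sigma_\lambda=\{y_1>\lambda\},\qquad\qquad\text{(X)}\quad\Sigma_\lambda=\{x_1>\lambda\}.$$

Reflection in $\partial\Sigma_\lambda$ is written $z\mapsto z_\lambda$, and $u_\lambda(z)=u(z_\lambda)$, $F_\lambda(z)=F(z_\lambda)$. Put $w_\lambda=(u-u_\lambda)\mathbf 1_{\Sigma_\lambda}$.

Let $P^\lambda_\tau$ be the semigroup killed on leaving $\Sigma_\lambda$. In case (Y), it is obtained from (2.1) by replacing $g_a(y-y')$ with

$$\mathbf 1_{\{y_1,y_1'>\lambda\}}\,g_a(y-y')\big(1-e^{-(y_1-\lambda)(y_1'-\lambda)/a}\big).$$

In case (X), it is obtained by inserting $\mathbf 1_{\{\tau<\tau_0\}}$ in the expectation, where $\tau_0$ is the exit time of $B$ from $\{x_1>\lambda\}$. Set

$$G_\lambda=\frac1{\Gamma(s)}\int_0^\infty\tau^{s-1}P_\tau^\lambda\,d\tau .$$

In both cases the kernel of $G_\lambda$ is symmetric, by time reversal. It is positive on $\Sigma_\lambda\times\Sigma_\lambda$, zero elsewhere, and bounded by the kernel of $G$. As $\lambda'\uparrow\lambda\le\infty$, the kernel of $G_{\lambda'}$ decreases almost everywhere to that of $G_\lambda$, where $G_\infty=0$. In case (X) this uses that the minimum of a Brownian path has no atoms.

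### 5.1. The Concentration Order

Let $\mathcal K$ be the cone of nonnegative functions on $\mathbb R^N$ that are nonincreasing functions of $|y|$ for almost every $x$. It is closed under products and almost everywhere limits. For $h\in L^1_{loc}$ put

$$M[h](x,\ell)=\int_{|y|<\ell}h(x,y)\,dy .$$

We write $h\succeq0$ if $M[h](x,\ell)\ge0$ for almost every $x$ and all $\ell>0$. We write $h\succ0$ if these inequalities are strict. The layer cake formula in $y$ gives

$$
h\succeq0,\quad\phi\in\mathcal K,\quad h\phi\in L^1\quad\Longrightarrow\quad\int h\phi\ge0. \tag{5.1}
$$

The last inequality is strict if $h\succ0$ and $\phi(x,\cdot)$ is nonconstant for a set of $x$ of positive measure.

In case (X), $G_\lambda$ preserves $\mathcal K$, because a convolution of radially nonincreasing functions is radially nonincreasing. Consequently, if $W\in\mathcal K$ and $G(W|h|)\in L^1_{loc}$, then

$$
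h\succeq0\quad\Longrightarrow\quad G_\lambda(Wh)\succeq0. \tag{5.2}
$$

Indeed, let $\phi$ be the indicator of $E\times\{|y|<\ell\}$ with $E$ bounded. Then $\int\phi\,G_\lambda(Wh)=\int h\,WG_\lambda\phi\ge0$ by (5.1).

The next lemma replaces the invariance of the operator under reflection.

**Lemma 5.1.** *Consider case (X) with $\lambda>0$, and suppose that $u\in\mathcal K$. Then, on $\Sigma_\lambda$,*

$$G_\lambda(F-F_\lambda)-w_\lambda\succ0 .$$

*Proof.* Let $h\ge0$ be radially nonincreasing and nonconstant on $\mathbb R^m$. We claim that

$$
a\longmapsto\int_{|y|<\ell}g_a*h\quad\text{is strictly decreasing wherever it is finite.} \tag{5.3}
$$

By the layer cake formula, it suffices to treat the indicator $h$ of a centered ball. The integral then equals $\int g_1(y)H(\sqrt a\,y)\,dy$, where $H=h*\mathbf 1_{\{|y|<\ell\}}$ is radially nonincreasing and nonconstant. This proves (5.3).

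For almost every $x$, the function $F(x,\cdot)$ is positive, radially nonincreasing, and tends to zero at infinity. So (5.3) applies to it.

Start $B$ at a point $x$ with $x_1>\lambda$. Let $\bar B$ be the reflection of $B$ before time $\tau_0$, and equal to $B$ afterwards. Then $\bar B$ is a Brownian motion started at $x_\lambda$. Since $\lambda>0$, we have $|\bar B|<|B|$ before $\tau_0$. Hence its functional in (2.1) satisfies $\bar A_\tau<A_\tau$ for all $\tau>0$.

Define

$$\tilde u(x,\cdot)=\frac1{\Gamma(s)}\int_0^\infty\tau^{s-1}\,\mathbb E_x\big[g_{A_\tau}*F(\bar B_\tau,\cdot)\big]\,d\tau .$$

The same expression with $\bar A_\tau$ in place of $A_\tau$ is $u_\lambda(x,\cdot)$. So (5.3) gives $u_\lambda-\tilde u\succ0$ on $\Sigma_\lambda$. On the other hand,

$$F(\bar B_\tau,\cdot)+\mathbf 1_{\{\tau<\tau_0\}}F(B_\tau,\cdot)=F(B_\tau,\cdot)+\mathbf 1_{\{\tau<\tau_0\}}F_\lambda(B_\tau,\cdot).$$

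Therefore $\tilde u+G_\lambda F=u+G_\lambda F_\lambda$. The left side is locally integrable, so all four terms are. We conclude that $G_\lambda(F-F_\lambda)-w_\lambda=u_\lambda-\tilde u\succ0$. ∎

### 5.2. An Eigenvalue on Half Spaces

By (K2), (1.3) and Hölder's inequality, $\mathcal H\subset L^2(V)$, where $L^2(V)=L^2(\mathbb R^N,V\,dz)$. The embedding $\mathcal H\subset L^2(V_1)$ is compact. To see this, approximate $u$ in $L^{p+1}(|x|^{-t})$ by bounded functions with compact support in $\{x\ne0\}$, and use Proposition 3.2.

The operator $h\mapsto G(V_0h)$ maps $L^2(V)$ to $\mathcal H$. By (K2) its norm on $\mathcal H$ is less than one. Hence

$$T=\sum_{j\ge0}(GV_0)^jGV_1$$

is bounded from $L^2(V_1)$ to $\mathcal H$, and compact on $L^2(V_1)$. By domination we may define

$$N_\lambda=\sum_{j\ge0}(G_\lambda V_0)^j\ \text{ on }L^2(V),\qquad T_\lambda=N_\lambda G_\lambda V_1\ \text{ on }L^2(V_1).$$

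The operator $T_\lambda$ is self-adjoint and positivity preserving, and it is compact by (K4). So its norm $\mu(\lambda)$ is an eigenvalue with a nonnegative eigenfunction supported in $\Sigma_\lambda$.

**Lemma 5.2.** *In both cases there is $\lambda_0\in[-\infty,\infty)$ such that $\mu(\lambda)\ge1$ if and only if $\lambda\le\lambda_0$.*

*Proof.* The function $\mu$ is nonincreasing. Suppose that $\lambda_n\uparrow\lambda\le\infty$ and $\mu(\lambda_n)\ge1$. Let $\phi_n\ge0$ be normalized eigenfunctions. Then $\phi_n\le T\phi_n$. By compactness of $T$, a subsequence is bounded above by one function $\Phi\in L^2(V_1)$. Hence

$$1\le\langle\phi_n,T_{\lambda_n}\phi_n\rangle\le\mu(\lambda)+\langle\Phi,(T_{\lambda_n}-T_\lambda)\Phi\rangle .$$

The last term tends to zero by dominated convergence. So $\mu(\lambda)\ge1$, and in particular $\lambda<\infty$. ∎

### 5.3. Proof of Theorem 1.2

Let $\lambda\in\mathbb R$ in case (Y), and $\lambda>0$ in case (X). Reflection does not increase $|x|$ on $\Sigma_\lambda$. With Hölder's inequality, this shows that $w_\lambda\in L^2(V)$. With the convexity of $f$, it also gives

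$$
F-F_\lambda\le f(x,u)-f(x,u_\lambda)\le Vw_\lambda\quad\text{on }\Sigma_\lambda. \tag{5.4}
$$

Put $e_\lambda=G_\lambda(Vw_\lambda)-w_\lambda\in L^2(V)$. Applying $N_\lambda=(I-G_\lambda V_0)^{-1}$, we obtain

$$
T_\lambda w_\lambda-w_\lambda=N_\lambda e_\lambda. \tag{5.5}
$$

If $T_\lambda\phi=\mu(\lambda)\phi$, it follows that

$$
(\mu(\lambda)-1)\int V_1\phi\,w_\lambda=\int V_1\phi\,N_\lambda e_\lambda. \tag{5.6}
$$

If $\mu(\lambda)<1$, then $T_\lambda^nw_\lambda\to0$ in $L^2(V_1)$. The convergence also holds in $L^{2^*}$, because $|T_\lambda^{n+1}w_\lambda|\le T|T_\lambda^nw_\lambda|$. Note finally that $w_\lambda$ depends continuously on $\lambda$ in $L^{2^*}$.

**Step 1: symmetry in $y$.** In case (Y) the reflection commutes with $G$, so $w_\lambda=G_\lambda(F-F_\lambda)$. By (5.4), $e_\lambda\ge0$. Since $f(x,\cdot)$ is strictly convex, $e_\lambda>0$ almost everywhere on $\Sigma_\lambda$ unless $w_\lambda=0$.

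For $\lambda>\lambda_0$, (5.5) gives $w_\lambda\le T_\lambda^nw_\lambda\to0$, so $w_\lambda\le0$. If $\lambda_0=-\infty$, then $u$ is monotone in $y_1$, which is impossible for a nonzero function in $L^{2^*}$. Thus $\lambda_0$ is finite, $w_{\lambda_0}\le0$ and $\mu(\lambda_0)\ge1$. For a nonnegative eigenfunction, the left side of (5.6) at $\lambda_0$ is nonpositive. This forces $w_{\lambda_0}=0$.

The same argument applies to every direction in $\mathbb R^m$. So each direction has a hyperplane of symmetry, away from which $u$ is nonincreasing. Translate so that the hyperplanes for the coordinate directions meet at $y=0$. Then $u$ is even in $y$. Any other hyperplane of symmetry also contains $y=0$, since otherwise $u$ would be periodic. Hence $u\in\mathcal K$, and therefore $V_0,V_1\in\mathcal K$.

**Step 2: symmetry in $x$.** Consider case (X) with $\lambda>0$, and let $\lambda_0$ now refer to this family. Lemma 5.1 and (5.4) give $e_\lambda\succ0$ on $\Sigma_\lambda$. By (5.2), the operators $G_\lambda V_0$ and $T_\lambda$ preserve the order $\succeq$. Thus

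$$
N_\lambda e_\lambda\succeq e_\lambda\succ0\quad\text{on }\Sigma_\lambda. \tag{5.7}
$$

For $\lambda>\max(\lambda_0,0)$, (5.5) gives $w_\lambda\preceq T_\lambda^nw_\lambda\to0$. So $w_\lambda\preceq0$.

Suppose that $\lambda_0>0$. Then $w_{\lambda_0}\preceq0$ and $\mu:=\mu(\lambda_0)\ge1$. By the spectral theorem,

$$\phi=\lim_{n\to\infty}\Big(\frac{I+T_{\lambda_0}}{1+\mu}\Big)^nu$$

is the projection of $u$ on the eigenspace of $\mu$. It is nonzero, because $u>0$ and this eigenspace contains a nonzero nonnegative function. It belongs to $\mathcal K$, because $u\in\mathcal K$ and $T_{\lambda_0}$ preserves $\mathcal K$.

Hence $V_1\phi$ is a nonzero element of $\mathcal K$, supported in $\Sigma_{\lambda_0}$. It tends to zero as $|y|\to\infty$ for almost every $x$. By (5.1), the left side of (5.6) is nonpositive. By (5.7) and the strict form of (5.1), the right side is positive. This contradiction shows that $\lambda_0\le0$.

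We have proved that $M[u](x,\ell)\le M[u](x_\lambda,\ell)$ for $x_1>\lambda\ge0$. The same holds for every direction in $\mathbb R^k$. So $M[u](\cdot,\ell)$ is radial and nonincreasing for every $\ell$. Since $u$ is radial in $y$, it is recovered from $M[u]$ by differentiation in $\ell$. Therefore $u$ is radial in $x$. ∎

## 6. Uniqueness and Nondegeneracy of Solution

Throughout this section $s=1$.

### 6.1. Hyperbolic Symmetry

We use the change of variables of [Be, MM, MS]. Put $r=|x|^R$ and $\theta=x/|x|$. Let $\mathbb H$ be the half space $\{(r,y):r>0\}$ with the metric $r^{-2}(dr^2+dy^2)$. Define

$$
\nu=\begin{cases}\frac1R\sqrt{\frac{(k-2)^2}4-\beta},&k\ge2,\\[2pt]-\frac1{2R},&k=1,\end{cases}\qquad
\sigma=\frac m2+\nu,\qquad\Lambda=\frac{m^2}4-\nu^2,\qquad\varepsilon=\frac{\sigma(p-1)}2 .
$$

Then $\Lambda=\sigma(m-\sigma)$ and $0<\sigma\le\frac{Q-2}{2R}$. Hence $\varepsilon\le1/R$, with equality when $k=1$. It follows that

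$$
0<\varepsilon<1,\qquad\nu+\varepsilon>0,\qquad2\nu+1>0,\qquad\varepsilon(\varepsilon+2\nu)\le\frac{k-1}{R^2}. \tag{6.1}
$$

For $\phi\in C_c^\infty(\{x\ne0\})$ and $\psi=|x|^{(Q-2)/2}\phi$, a direct computation gives

$$
\|\phi\|^2-\beta\int\frac{\phi^2}{|x|^2}=R\int_{\mathbb H\times S^{k-1}}\big(|\nabla_{\mathbb H}\psi|^2+R^{-2}|\nabla_\theta\psi|^2-\Lambda\psi^2\big). \tag{6.2}
$$

Also $\int|x|^{-2}\phi^2=R^{-1}\int\psi^2$ and $\int|x|^{-t}|\phi|^{p+1}=R^{-1}\int|\psi|^{p+1}$.

Dilations, translations in $y$ and the Kelvin transform act on $\psi$ by isometries of $\mathbb H$, and they generate its isometry group. By (K5), this group acts isometrically on $\mathcal H$ and preserves (1.1).

Let $u$ solve (1.1). By Theorem 1.2, $v=R^{-2/(p-1)}|x|^{(Q-2)/2}u$ is a function on $\mathbb H$. It belongs to $L^{p+1}(\mathbb H)$ and solves $-\Delta_{\mathbb H}v-\Lambda v=v^p$. Since $Q>m+1$, the exponent is subcritical on $\mathbb H$. So $v$ is smooth and positive.

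**Lemma 6.1.** *The function $v$ is a nonincreasing function of the distance $\rho$ from a point $o\in\mathbb H$.*

*Proof.* The isometries preserving $v$ form a compact group, because $0\ne v\in L^{p+1}$. So they have a common fixed point $o$. Apply Theorem 1.2 to the images of $u$ under isometries. For each point at infinity we obtain a geodesic ending there, such that $v$ is invariant under reflection in every hyperplane containing that geodesic. All these geodesics must pass through $o$. Hence $v$ is invariant under every reflection fixing $o$. Monotonicity follows from the monotonicity in $|y-y_0|$. ∎

After a dilation and a translation, $o=(1,0)$ and $\cosh\rho=(1+r^2+|y|^2)/2r$. Then

$$
v''+m\coth\rho\;v'+\Lambda v+v^p=0,\qquad v'(0)=0. \tag{6.3}
$$

We call such a function $v$ a *profile*. The function $-v'\ge0$ is a nontrivial regular solution, with $i=1$, of

$$
\psi''+m\coth\rho\;\psi'+\Big(\Lambda+pv^{p-1}-\frac{i(i+m-1)}{\sinh^2\rho}\Big)\psi=0. \tag{6.4}
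$$

So $v'<0$ for $\rho>0$, and $v''(0)<0$.

Let $(\rho,\omega)$, $\omega\in S^m$, be polar coordinates at $o$. The following lemma is proved in the Appendix.

**Lemma 6.2.** *Let $v$ be a profile, let $W$ be $v^{p-1}$ or $pv^{p-1}$, and let $Y$ be a spherical harmonic on $S^m$. Suppose that $\phi=|x|^{-(Q-2)/2}\psi(\rho)Y(\omega)$ belongs to $\mathcal H\setminus\{0\}$ and solves $L\phi-\beta|x|^{-2}\phi=R^2|x|^{-2}W\phi$. Then, as $\rho\to\infty$,*

$$
e^{\sigma\rho}\psi\to c\ne0,\qquad\psi'+\sigma\psi=O(e^{-(\sigma+2\varepsilon)\rho}). \tag{6.5}
$$

*This applies in particular to $\psi=v$. Moreover, $v'+\sigma v\tanh\rho>0$ for large $\rho$.*

### 6.2. The Radial Equation

We use the energy of Kwong and Li [KL], as in [MS], and compare solutions as Shioji and Watanabe do [SW]. We give the argument in full in order to cover $k=1$, $k=2$ and $m=1$.

**Proposition 6.3.** *There is only one profile. Equation (1.5) has no nonzero solution in $\mathcal H$ of the form $|x|^{-(Q-2)/2}\psi(\rho)$.*

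*Proof.* Write $\mathsf s=\sinh\rho$ and

$$\delta=\frac{m(p-1)}{2(p+3)},\qquad a=\frac m2-\delta,\qquad h=\mathsf s^av .$$

We have $0<\delta\le\frac m{2(Q-1)}<\frac12$. If $k\ge2$, then $\delta<m(p-1)/4\le\varepsilon$. If $k=1$, then $\delta=-\nu=\varepsilon/2$. Equation (6.3) becomes

$$\mathsf s^{4\delta}h''+\tfrac12(\mathsf s^{4\delta})'h'+Zh+h^p=0,\qquad Z=(\delta^2-\nu^2)\,\mathsf s^{4\delta}+a(a+1-m)\,\mathsf s^{4\delta-2}.$$

Therefore

$$E=\tfrac12\mathsf s^{4\delta}h'^2+\tfrac12Zh^2+\frac{h^{p+1}}{p+1}\qquad\text{satisfies}\qquad E'=\tfrac12Z'h^2 .$$

**Step 1: $E>0$ on $(0,\infty)$.** If $\delta^2<\nu^2$, then $\nu>\delta$, and Lemma 6.2 gives $E=O(e^{2(\delta-\nu)\rho})\to0$ at infinity.

Let $m\ge2$. Then $a+1-m<0$, and $E=O(\rho^{m+2\delta-2})\to0$ at the origin. If $\delta^2\ge\nu^2$, then $Z'>0$. Otherwise $Z'$ changes sign once, from positive to negative, and $E(\infty)=0$. In both cases $E>0$.

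Let $m=1$. If $\delta^2\ge\nu^2$, then $Z>0$. Otherwise $Z'<0$ and $E(\infty)=0$. Again $E>0$.

**Step 2: uniqueness.** Let $\tilde v$ be another profile, with energy $\tilde E$, and put $w=\tilde v/v$. By uniqueness for the initial value problem, we may assume that $w(0)>1$. We have

$$
(\mathsf s^mv^2w')'=\mathsf s^mv^{p+1}(w-w^p). \tag{6.6}
$$

So $w'<0$ on a maximal interval $(0,\rho_*)$, with $\rho_*\le\infty$. By Lemma 6.2, $w$ is bounded and $w'=O(e^{-2\varepsilon\rho})$. Hence $\mathsf s^mv^2w'=O(e^{-2(\nu+\varepsilon)\rho})$ at infinity. This flux therefore vanishes at both $0$ and $\rho_*$, and (6.6) forces $w<1$ near $\rho_*$.

Now consider

$$X=w^2E-\tilde E=-\tfrac12\mathsf s^{4\delta}hw'(2wh'+w'h)+\frac{h^{p+1}}{p+1}(w^2-w^{p+1}).$$

We have $X(0+)=0$ and $X'=2ww'E<0$ on $(0,\rho_*)$. The last term of $X$ is positive near $\rho_*$.

We claim that the first term tends to zero at $\rho_*$. This is clear if $\rho_*<\infty$. At infinity the term is

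$$O\Big(e^{2(\delta-\nu-\varepsilon)\rho}\big(|h'/h|+|w'|\big)\Big).$$

For $k\ge2$ the exponent is negative. For $k=1$ it is zero, but then $h'/h\to-\delta-\nu=0$. This proves the claim. Thus $\liminf_{\rho\to\rho_*}X\ge0$, a contradiction.

**Step 3: the linearized equation.** Given $\psi\ne0$ as in the statement, put $w=\psi/v$ and normalize $w(0)=1$. Then

$$(\mathsf s^mv^2w')'=-(p-1)\,\mathsf s^mv^{p+1}w .$$

As before, $w'<0$ on a maximal interval $(0,\rho_*)$, and now $w<0$ near $\rho_*$. The function

$$X_1=-\mathsf s^{4\delta}hh'w'-\frac{p-1}{p+1}h^{p+1}w$$

satisfies $X_1(0+)=0$ and $X_1'=2w'E<0$ on this interval. The estimate of Step 2 gives $\liminf_{\rho\to\rho_*}X_1\ge0$, again a contradiction. ∎

### 6.3. A Supersolution

To handle perturbations that depend on $\theta$, we use the power $v^{(p+1)/2}$. In the one-dimensional problem of Felli and Schneider [FS] this power is an exact eigenfunction. Here it is a strict supersolution. The first step of the proof is a differentiation in the spirit of Obata's argument.

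**Lemma 6.4.** *We have $v'+\sigma v\tanh\rho>0$ for all $\rho>0$. With $j=(p+1)/2$,*

$$
\Big(-\Delta_{\mathbb H}-\Lambda-pv^{p-1}+\frac{k-1}{R^2}\Big)v^j>0\quad\text{on }\mathbb H. \tag{6.7}
$$

*Proof.* Put $q=v^{-1/\sigma}$ and $b=q'\coth\rho-q$. The function $b$ is smooth and even, and the first assertion says that $b<0$ for $\rho>0$. By Lemma 6.2 this holds for large $\rho$. Equation (6.3) reads

$$q\,(q''-q+mb)=(\sigma+1)(q'^2-q^2)+\sigma^{-1}q^{2-2\varepsilon}.$$

Differentiate this and use $q''-q=b+b'\tanh\rho$. The result is

$$
q\tanh\rho\;b''+\Big[\Big(m+1+\frac1{\cosh^2\rho}\Big)q-(2\sigma+1)q'\tanh\rho\Big]b'
=q'\Big[(2\nu+1)b+\frac{2-2\varepsilon}\sigma q^{1-2\varepsilon}\Big].
$$

At a nonnegative maximum of $b$ with $\rho>0$, the left side is nonpositive and the right side is positive, by (6.1). If $b(0)\ge0$, divide by $\rho$ and let $\rho\to0$. Since $q''(0)>0$, this gives $b''(0)>0$, so the origin is not a maximum point. Hence $b<0$ everywhere.

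Next let $P=v^{p+1}+j(v'^2-\sigma^2v^2)$. By (6.3) and the first assertion,

$$P'=-2jm\,v'\,(v'\coth\rho+\sigma v)>0\quad\text{for }\rho>0 .$$

Since $P(\infty)=0$, we get $P<0$. Therefore

$$
\frac{(-\Delta_{\mathbb H}-\Lambda-pv^{p-1})v^j}{v^j}=(j-1)\Big(\Lambda-v^{p-1}-j\frac{v'^2}{v^2}\Big)>(j-1)(\Lambda-j\sigma^2)=-\varepsilon(\varepsilon+2\nu).
$$

The last inequality in (6.1) now gives (6.7). ∎

### 6.4. Proof of Theorem 1.3

The description of the solutions follows from Theorem 1.1, Lemma 6.1 and Proposition 6.3. The function $U$ is a multiple of $r^{-(Q-2)/2R}v(\rho)$, so it decreases in $|y|$. Since $r\,\partial_r\rho\ge-\coth\rho$, Lemma 6.4 gives $r\,\partial_r\log v<\sigma\le(Q-2)/2R$. Hence $U$ also decreases in $|x|$.

Varying $(\kappa,y_0)$ moves the center $o$. Since $|v'|\le\sigma v$, the difference quotients of $U_{\kappa,y_0}$ at $(1,0)$ are bounded by $CU$. By the equation, they are bounded in $\mathcal H$. Their limits are $m+1$ independent solutions of (1.5), corresponding to $v'(\rho)$ times the coordinates of $\omega$. We show that there are no others.

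Let $\phi\in\mathcal H$ solve (1.5). Its average over $\theta$ and the remainder are both solutions, so we treat them separately.

*Suppose that $\phi$ has zero average over $\theta$.* For $k=1$ this means that $\phi$ is odd in $x$. Then $\phi$ is a limit in $\mathcal H$ of $C_c^\infty$ functions with zero average. Such functions vanish on $\{x=0\}$, so we may take them to be supported in $\{x\ne0\}$. Apply to them (6.2), the Poincaré inequality on $S^{k-1}$, and the ground state substitution with $v^j$. By Fatou's lemma, $\psi=|x|^{(Q-2)/2}\phi$ satisfies

$$0=\|\phi\|^2-\int\big(\beta|x|^{-2}+p|x|^{-t}U^{p-1}\big)\phi^2\ge R\int_{\mathbb H\times S^{k-1}}\Omega\,\psi^2 .$$

Here $\Omega>0$ is the left side of (6.7) divided by $v^j$. Hence $\phi=0$.

*Suppose that $\phi$ does not depend on $\theta$.* Its components along spherical harmonics in $\omega$ are weighted averages of $\phi$ under the isometries fixing $o$. So each component $|x|^{-(Q-2)/2}\psi(\rho)Y(\omega)$ lies in $\mathcal H$ and solves (1.5). If $Y$ has degree $i$, then $\psi$ is a regular solution of (6.4).

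For $i=0$, Proposition 6.3 gives $\psi=0$. For $i=1$, $\psi$ is a multiple of $v'$. Let $i\ge2$ and $\psi\ne0$. We may assume that $w=-\psi/v'$ is positive for small $\rho>0$. Since

$$(\mathsf s^mv'^2w')'=\big(i(i+m-1)-m\big)\,\mathsf s^{m-2}v'^2w,$$

the flux $\mathsf s^mv'^2w'$ is positive and increasing on $(0,\infty)$. On the other hand, it equals

$$\mathsf s^m\big[\psi\,(v''+\sigma v')-v'(\psi'+\sigma\psi)\big].$$

By (6.3) and (6.5), $v''+\sigma v'=O(e^{-(\sigma+2\varepsilon)\rho})$. So the flux is $O(e^{-2(\nu+\varepsilon)\rho})$ and tends to zero. This contradiction completes the proof. ∎

### 6.5. Proof of Corollary 1.4

By (K5), $u\le C(1+d)^{2-Q}$, so $u\in L^{2^*}$. Let $\chi\in C_c^\infty$ equal one near the origin, and put $\chi_n=\chi(x/n,y/n^R)$. Then

$$\|\chi_nu\|^2=\int\chi_n^2u^{2^*}+\int u^2|\nabla_\gamma\chi_n|^2$$

is bounded, by Hölder's inequality. Thus $u\in\mathcal H$, and Theorem 1.3 applies.

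For $\gamma=1$, let $D=(1+|x|^2)^2+|y|^2$. Then $|\nabla_\gamma D|^2=16|x|^2D$ and $-LD=4k+4(Q+2)|x|^2$. Hence $LD^{-(Q-2)/4}=k(Q-2)D^{-(Q+2)/4}$. This is the known solution from [GV], and it gives the stated formula. ∎

## 7. Symmetry of Extremals for Negative $\beta$

### 7.1. Proof of Theorem 1.5

Put $\nu^2=\frac{(k-2)^2}4-\beta$ and $\Lambda=\frac{m^2}4-\nu^2$. Give all spheres their invariant probability measure. On $H^1(\mathbb H\times S^{l-1})$ define

$$J_{l,R}(v)=\frac{\int\big(|\nabla_{\mathbb H}v|^2+R^{-2}|\nabla_\theta v|^2-\Lambda v^2\big)}{\big(\int|v|^{p+1}\big)^{2/(p+1)}}.$$

The numerator is equivalent to the square of the $H^1$ norm, since $\Lambda<m^2/4$. By (6.2), the extremals in question correspond to the minimizers of $J_{k,1}$.

Choose

$$R=\sqrt{\frac{n-2}{k-2}}>1,\qquad\beta'=\frac{(n-2)^2}4-R^2\nu^2,\qquad t'=2-\frac{p-1}2(n-2+Rm).$$

The hypotheses say that $0\le\beta'<\frac{(n-2)^2}4$ and $0\le t'<2$. Up to a constant, $J_{n,R}$ is the quotient of (1.3) on $\mathbb R^n\times\mathbb R^m$ with parameters $\gamma=R-1$, $\beta'$ and $t'$. By Theorems 1.1 and 1.3, its minimizers are exactly the multiples of the isometric images of one radial function $v_0$ on $\mathbb H$. Clearly $J_{k,1}(v_0)=J_{n,R}(v_0)$.

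We now verify a special case of the Lévy–Gromov inequality. Let $I_1$ and $I_2$ be the isoperimetric profiles, on $[0,1]$, of the unit sphere $S^{k-1}$ and of the $(n-1)$-dimensional sphere of radius $R$. Both vanish at the endpoints. Computing with spherical caps gives

$$-I_1I_1''=k-2+\frac{I_1'^2}{k-2},\qquad-I_2I_2''=k-2+\frac{I_2'^2}{n-2}.$$

At a negative minimum of $I_1-I_2$ we would have $I_1'=I_2'$ and $-I_1I_1''<-I_2I_2''$. This contradicts $n>k$. So $I_1\ge I_2$.

For $v\in H^1(\mathbb H\times S^{k-1})$ and $\xi\in\mathbb H$, let $v^\sharp(\xi,\cdot)$ be the function on $S^{n-1}$ which is equimeasurable with $v(\xi,\cdot)$ and is a nonincreasing function of the distance from a fixed pole. The coarea formula and $I_1\ge I_2$ give the Pólya–Szegő inequality, as in [BM]:

$$R^{-2}\int|\nabla_\theta v^\sharp|^2\le\int|\nabla_\theta v|^2 .$$

Rearrangement is a contraction in $L^2$, so also $\int|\nabla_{\mathbb H}v^\sharp|^2\le\int|\nabla_{\mathbb H}v|^2$. Therefore

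$$J_{k,1}(v)\ge J_{n,R}(v^\sharp)\ge J_{n,R}(v_0)=J_{k,1}(v_0).$$

Thus $v_0$ minimizes $J_{k,1}$. If $v$ is any minimizer, then $v^\sharp$ is a multiple of an isometric image of $v_0$. In particular, $v^\sharp(\xi,\cdot)$ is constant, and so $v(\xi,\cdot)$ is the same constant. ∎

## 8. Appendix

### 8.1. Proof of Lemma 6.2

Let $i$ be the degree of $Y$, and put

$$\varphi=(\cosh\rho)^{-\sigma}(\tanh\rho)^i,\qquad W_i=\frac{(\sigma+i)(\sigma+i+1)}{\cosh^2\rho}.$$

A computation gives $(-\Delta_{\mathbb H}-\Lambda)(\varphi Y)=W_i\,\varphi Y$. Regard $Y$ as a homogeneous polynomial. Up to a constant, the corresponding function on $\mathbb R^N$ is

$$
\Phi=|x|^{-\alpha}(1+r^2+|y|^2)^{-\sigma}\;Y\Big(\frac{(2y,\ r^2+|y|^2-1)}{1+r^2+|y|^2}\Big),\qquad\alpha=\frac{k-2}2-R\nu .
$$

Here $\alpha=0$ if $\beta=0$, and $0<\alpha<\frac{k-2}2$ otherwise. Since $2R\sigma=Q-2-2\alpha$, direct estimates show that $\Phi\in\mathcal H$.

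The function $\Phi$ solves $L\Phi-\beta|x|^{-2}\Phi=R^2|x|^{-2}W_i\Phi$ weakly in $\mathbb R^N$. Indeed, $|x|^{-2}W_i\in L^{Q/2}$. If $\beta=0$, then $\Phi$ is $C^2$. If $\beta>0$, then $k\ge3$ and $C_c^\infty(\{x\ne0\})$ is dense in $\mathcal H$.

Test the equation of $\Phi$ with $\phi$, and that of $\phi$ with $\Phi$. This gives

$$\int_0^\infty(W-W_i)\,\psi\varphi\,\sinh^m\rho\,d\rho=0,$$

with absolute convergence. Put $\Psi=\psi/\varphi$ and $\varpi=\varphi^2\sinh^m\rho$, so that $\varpi\asymp e^{-2\nu\rho}$ at infinity. We have $(\varpi\Psi')'=-\varpi(W-W_i)\Psi$, and $\varpi\Psi'$ vanishes at the origin. Hence

$$
\varpi\Psi'(\rho)=\int_\rho^\infty\varpi\,(W-W_i)\,\Psi. \tag{8.1}
$$

In particular, $\Psi'=o(e^{2\nu\rho})$.

We claim that $\Psi$ is bounded. This is immediate if $\nu<0$. Let $\nu\ge0$. Since $v$ is nonincreasing and lies in $L^{p+1}(\mathbb H)$, we have $W-W_i=O(e^{-c\rho})$ for some $c>0$. Initially $\Psi=O(e^{b\rho})$ with $b=2\nu+c/2$. Whenever such a bound holds with $0\le b<2\nu+c$, (8.1) gives $\Psi'=O(e^{(b-c)\rho})$. We may then replace $b$ by $\max(b-c/2,0)$. After finitely many steps $b=0$, which proves the claim.

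Applied to $\psi=v$, the claim gives $W=O(e^{-2\varepsilon\rho})$. By (6.1) and (8.1), for large $\rho$,

$$|\Psi'(\rho)|\le Ce^{-2\varepsilon\rho}\sup_{[\rho,\infty)}|\Psi| .$$

So $\Psi$ has a limit. If the limit were zero, integrating this estimate would force $\Psi$ to vanish for large $\rho$, and hence identically. Since $\varphi'/\varphi=-\sigma+O(e^{-2\rho})$, we obtain (6.5).

Finally, take $\psi=v$ and $i=0$. Now $W\asymp e^{-2\varepsilon\rho}$ with $\varepsilon<1$, so $W>W_0$ for large $\rho$. By (8.1), $(v\cosh^\sigma\rho)'>0$ there. This is the last assertion. ∎
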